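# The Wide-Band Anderson Impurity Model Is Isomorphic to a Free Fermi Gas at Every Interaction Strength and Relaxes within the Kondo Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that, for every interaction strength $U$, the Møller morphism of the Anderson impurity model with wide-band leads exists and is a $C^*$-isomorphism onto the algebra of the free leads. On local observables it is approached in operator norm at an explicit exponential rate. For strong interaction this rate is asymptotic to $\sqrt{2/(\pi e)}$ times the Kondo temperature. Consequently, the model relaxes to a unique steady state at all voltages and temperatures, including zero temperature, and this state is real-analytic in $U$, the level energy and the magnetic field. The proof rests on the positivity of an exchange operator at complex conjugate parameters. The same argument proves the Kretschmann–Werner conjecture that the partial flip channel is forgetful.

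**Key words:** Anderson impurity model, Kondo temperature, Møller morphism, nonequilibrium steady state, asymptotic abelianness, Yang–Baxter relation, quantum channel with memory.

## §1. Introduction

The Anderson model [1, 2] describes an electronic level with Coulomb energy $U$ and tunnelling width $\Gamma$, coupled to free Fermi leads. It is the standard model of a magnetic impurity and of a quantum dot. Calculations of transport through the dot presuppose that the system approaches a steady state which does not depend on how the dot was prepared.

Algebraic scattering theory [3–5] reduces this assumption to the existence of the *Møller morphism*, a norm limit that compares the interacting and the free evolution of observables. For locally interacting fermions the limit was constructed by Botvich and Malyshev [6] and, with applications to transport, in [7–9]. These works allow quite general samples and leads, but the interaction must be small. Spectral methods [10] require instead a small coupling to reservoirs at positive temperature. To our knowledge, relaxation has not been proved in the Kondo regime, where $U\gg\Gamma$ and the temperature is low. As noted in [9], some approximate simulations with lattice leads even show persistent oscillations [11].

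The difficulty is that this regime is governed by an exponentially small scale, the *Kondo temperature*
$$
T_K=\sqrt{\frac{|U|\Gamma}{2}}\,\exp\Bigl\{-\frac{\pi|U|}{8\Gamma}+\frac{\pi\Gamma}{2|U|}\Bigr\}.
$$
This scale is known from the Bethe ansatz, which also predicts that equilibrium quantities are analytic in $U$ [2, 12, 13]. Numerical studies indicate that the relaxation time is of order $1/T_K$, and they reach the Kondo regime out of equilibrium by analytic continuation in $U$ [14, 15]. Termwise estimates of the Dyson series do not detect this scale.

Here we solve the relaxation problem for the wide-band model at all $U$ and $\Gamma>0$. We show that a dot observable $X$, evolved for a time $t$, differs in norm from an observable of the incoming fields by at most
$$
2(1+\lambda t)^6e^{-\lambda t}\|X\|.
$$
The rate $\lambda>0$ is explicit, and $\lambda\sim\sqrt{2/(\pi e)}\,T_K$ as $|U|/\Gamma\to\infty$ (Theorem 3.1). No state enters this estimate, so it holds for all temperatures and voltages and for non-Gaussian states of the leads. In §6 we deduce the Møller isomorphism, exponential asymptotic abelianness, convergence to the steady state, analyticity in $U$, and stability under small local perturbations. We do not prove that $\lambda$ is optimal, and we do not treat leads of finite bandwidth.

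Three known constructions are used. The first is the description of a white-noise coupling by a boundary value problem whose interaction representation is a causal propagator, due in the bosonic case to Chebotarev [16] and Gregoratti [17]. The second is the series product of two such propagators [18]. The third is an $R$-matrix of the kind found by Shastry for the Hubbard chain [19], which is related to the Anderson model by a continuum limit (see [20]). We derive the forms that we need directly.

The new step concerns two impurities with *complex conjugate* parameters. Their exchange operator is positive, and this bounds the nonunitary Heisenberg evolution uniformly in time. The Phragmén–Lindelöf principle then carries exponential decay from weak to arbitrary interaction. Related quasilocality estimates for the Heisenberg chain were obtained in the Hilbert–Schmidt norm in [21]; that norm does not control states at low temperature.

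The mechanism is easiest to see in a finite-dimensional example, which we treat first.

## §2. The partial flip channel and a positive exchange operator

Let a memory and $N$ inputs be copies of $\mathbb C^d$, labelled $0,1,\dots,N$, and let $P_{jk}$ interchange two copies. The *partial flip channel* applies the gates $\cos\eta\,P_{0j}+i\sin\eta$ for $j=1,\dots,N$. If $\cos\eta\neq0$, their product is proportional to
$$
M(w)=(w+P_{0N})\cdots(w+P_{01}),\qquad w=i\tan\eta .
$$
Let $X$ act on the memory and on a finite-dimensional reference system. Let $\mathsf E$ be the normalized partial trace over the memory, and set
$$
f_N(w)=(1-\mathsf E)\bigl(M(w)^{-1}XM(w)\bigr).
$$
The channel is *forgetful* if $\|f_N\|\to0$ uniformly in $\|X\|\le1$ and in the reference system. Kretschmann and Werner [22] proved this near the complete flip and conjectured it whenever $\cos\eta\ne0$. Product inputs were treated in [23].

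The following lemma will also be used in §4.

**Lemma 2.1.** *Let $A$, $B$, $B^{-1}$, $G$ and $X$ act on a pre-Hilbert space and have adjoints there. Suppose that*
$$
A^*GA=BGB^*,\qquad c\le G\le\chi c\quad\text{for some }c>0, \tag{2.1}
$$
*that $X$ is bounded, and that $X^*$ commutes with $A$. Then $\|B^{-1}XB\|\le\chi\|X\|$.*

*Proof.* By (2.1), $\|B^*\psi\|^2\le\chi\|A\psi\|^2$ and $\|A\psi\|^2\le\chi\|B^*\psi\|^2$ for all $\psi$. Hence
$$
\|B^*X^*\psi\|^2\le\chi\|X^*A\psi\|^2\le\chi^2\|X\|^2\|B^*\psi\|^2 .
$$
Thus $\|B^*X^*(B^*)^{-1}\|\le\chi\|X\|$, and we take adjoints. ∎

Now let $w$ be complex, with $x=\operatorname{Re}w$. Add a second memory $0'$ and put $G=1+2xP_{00'}$. Then
$$
(\bar w+P_{0'j})\,G\,(w+P_{0'j})=(w+P_{0j})\,G\,(\bar w+P_{0j}), \tag{2.2}
$$
since both sides equal
$$
1+|w|^2+2x\bigl(P_{0j}+P_{0'j}+|w|^2P_{00'}+wP_{00'}P_{0j}+\bar wP_{0j}P_{00'}\bigr).
$$
Apply (2.2) for $j=N,\dots,1$, using $[P_{0j},P_{0'k}]=0$ for $j\ne k$. This gives $A^*GA=BGB^*$, where $B=M(w)$ and $A$ is the same product for the memory $0'$. Fix $0<a<1/2$. By Lemma 2.1,
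$$
\|f_N(w)\|\le2\,\frac{1+2a}{1-2a}\,\|X\|\qquad\text{for }|\operatorname{Re}w|<a .
$$

Next, $f_N$ vanishes to order at least $N$ at $w=0$. Indeed, if $Z$ acts trivially on the input $j$ and $P=P_{0j}$, then
$$
(w+P)^{-1}Z(w+P)=\frac{w\,(wZ+[Z,P])-PZP}{w^2-1}.
$$
The term $PZP$ acts trivially on the memory. It is unchanged by the remaining conjugations and is annihilated by $1-\mathsf E$. The other term has gained a factor $w$.

The function $\tan(\pi w/4a)$ maps the strip $|\operatorname{Re}w|<a$ conformally onto the unit disk. The Schwarz lemma therefore gives the conjectured result.

**Theorem 2.1.** *If $\cos\eta\neq0$, the partial flip channel is forgetful in every dimension $d$. For $0<a<1/2$,*
$$
\|f_N(i\tan\eta)\|\le2\,\frac{1+2a}{1-2a}\Bigl(\tanh\frac{\pi|\tan\eta|}{4a}\Bigr)^{N}\|X\| .
$$

## §3. The Anderson model as a boundary value problem and its interaction representation

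The one-particle space consists of vectors $(a,f)$. Here $a\in\mathbb C^2$ is the spinor amplitude on the dot, and $f=(f_l)$, with $f_l\in L_2(\mathbb R;\mathbb C^2)$, describes finitely many leads. Each lead is unfolded so that $x>0$ is its incoming part and $x<0$ its outgoing part.

Let $g_l\ge0$ be the tunnelling amplitudes, with $\Gamma=\frac12\sum_lg_l^2>0$. Let $\varepsilon$ be a Hermitian $2\times2$ matrix, which contains the level energy and the magnetic field. The wide-band one-particle Hamiltonian is
$$
h(a,f)=\Bigl(\varepsilon a-\frac i2\sum_lg_l\bigl(f_l(+0)+f_l(-0)\bigr),\ if'\Bigr)
$$
on the domain
$$
f_l\in W_2^1(\mathbb R\setminus\{0\}),\qquad f_l(-0)-f_l(+0)=g_la .
$$
Integration by parts shows that $h$ is symmetric. For $\operatorname{Im}z>0$, the equation $(h-z)(a,f)=y$ is solved by finding successively $f$ on $x>0$, then $a$, then $f$ on $x<0$. For $\operatorname{Im}z<0$ the order is reversed. Hence $h$ is self-adjoint.

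After an orthogonal transformation of the index $l$, only one lead is coupled, with amplitude $g=\sqrt{2\Gamma}$. The other leads move freely, and we omit them from the formulas.

Let $\Lambda$ and $d\Lambda$ denote fermionic second quantization. Let $d_\uparrow,d_\downarrow$ be the annihilation operators of the dot and $n_\uparrow,n_\downarrow$ their occupation numbers. The Anderson Hamiltonian is
$$
H=d\Lambda(h)+V,\qquad V=U\bigl(n_\uparrow-\tfrac12\bigr)\bigl(n_\downarrow-\tfrac12\bigr)=\frac U4\,\Pi,\qquad \Pi=(-1)^{n_\uparrow+n_\downarrow},
$$
with $U\in\mathbb R$. The form $Un_\uparrow n_\downarrow$ differs from this by a constant and a shift of $\varepsilon$.

The formula $\tau_t(X)=e^{itH}Xe^{-itH}$ defines a strongly continuous automorphism group of the $C^*$-algebra $\mathcal A$ of the canonical anticommutation relations. We write $\tau^0_t$ for the group with $U=0$. The Fock representation serves only to compute norms; Fermi seas will enter in §6 as states on $\mathcal A$.

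Let $\mathcal D$ be the algebra of the dot and $\mathcal B$ that of the leads. Let $\mathcal B[x,y]$ be generated by the lead fields supported in $[x,y]$, and let $\mathcal A[x,y]$ be generated by $\mathcal D$ and $\mathcal B[x,y]$. Elements of $\mathcal A_\ell=\mathcal A[-\ell,\ell]$, $\ell\ge0$, are called *local*. The free dynamics is
$$
\sigma_t(X)=\Lambda(T_t)^*X\Lambda(T_t),\qquad T_t(a,f)=(a,f(\cdot+t)).
$$
It fixes $\mathcal D$ and maps $\mathcal B[x,y]$ onto $\mathcal B[x+t,y+t]$.

Let $\gamma_1,\dots,\gamma_4$ be the Majorana operators $d+d^*$ and $i(d^*-d)$ for the two spins, so that $\Pi=-\gamma_1\gamma_2\gamma_3\gamma_4$. Let $\vartheta_j$ be conjugation by the unitary $\gamma_j(-1)^{\widehat N}$, where $\widehat N$ is the particle number. It changes the sign of $\gamma_j$ and fixes both $\mathcal B$ and the other $\gamma_k$. From now on,
$$
\mathsf E=\prod_{j=1}^4\frac{1+\vartheta_j}{2}.
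$$
This is a contraction on all bounded operators. Every $Y\in\mathcal A[x,y]$ has an expansion in ordered products $\gamma_I$:
$$
Y=\sum_{I\subset\{1,2,3,4\}}\gamma_IB_I,\qquad B_I=\mathsf E(\gamma_I^*Y)\in\mathcal B[x,y]. \tag{3.1}
$$
In particular, $\mathsf E$ is a conditional expectation of $\mathcal A$ onto $\mathcal B$.

For $U\ne0$ define $\lambda>0$ by
$$
\lambda^2+b\Bigl(1+\log\frac{\lambda^2}{b}\Bigr)=\Gamma^2-\frac{U^2}{4},\qquad b=\frac{|U|\Gamma}{\pi}. \tag{3.2}
$$
The left side increases from $-\infty$ to $+\infty$, so the root is unique. For $U=0$ put $\lambda=\Gamma$. Equation (3.2) can be rewritten as
$$
\lambda=\sqrt{\frac{2}{\pi e}}\;T_K\,e^{-\lambda^2/2b},
$$
and $\lambda^2/b\to0$ as $|U|/\Gamma\to\infty$. This gives the asymptotics stated in §1.

**Theorem 3.1.** *For all $U\in\mathbb R$, $\Gamma>0$ and $\varepsilon$, and for all $X\in\mathcal D$ and $t\ge0$,*
$$
\|\tau_t(X)-\mathsf E\tau_t(X)\|\le2D(t)\|X\|,\qquad D(t)=(1+\lambda t)^6e^{-\lambda t}. \tag{3.3}
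$$

The proof occupies the rest of this section and §§4–5. We first pass to the interaction representation and allow complex parameters.

For $g\in\mathbb C$, $\Gamma=g^2/2$ and $s\le t$, put
$$
m_g(t,s)(a,f)=\bigl(a(t),\ f+g\,1_{(s,t)}\,a(\cdot)\bigr),\qquad a'(r)=-\Gamma a(r)-gf(r),\quad a(s)=a. \tag{3.4}
$$
These operators are bounded, strongly continuous in $(t,s)$, and entire in $g$. They satisfy $m_g(t,r)m_g(r,s)=m_g(t,s)$. They are invertible, because the equation can be solved backwards in the form $a'=\Gamma a-g(f+ga)$.

If $(\tilde a,\tilde f)$ evolves with the parameter $\bar g$, then
$$
\frac d{dr}\langle\tilde a,a\rangle+\langle\tilde f+\bar g\tilde a,\,f+ga\rangle-\langle\tilde f,f\rangle=0 .
$$
Hence $m_g^{-1}=m_{\bar g}^*$.

We consider $F_g=\Lambda(m_g)$ on the space $\mathcal F_0$ of finite-particle vectors. It is bounded and invertible on each $n$-particle sector. For a propagator $F$ of this kind and a bounded number-conserving operator $Z$, write
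$$
F[Z](t,s)=\sum_{n\ge0}\ \int_{s<r_1<\dots<r_n<t}F(t,r_n)Z\,F(r_n,r_{n-1})\cdots Z\,F(r_1,s)\,dr
$$
for the Dyson series. It converges in norm on each sector, and $(F[Z])[Z']=F[Z+Z']$. For complex $g$ and $U$ set
$$
M_{g,U}=F_g[-iU\Pi/4].
$$
The operator $F_g^{-1}M_{g,U}$ solves a linear equation with coefficient $-iV(t)$, where $V(t)=F_g^{-1}VF_g$. Conjugating the parameters replaces $V(t)$ by its adjoint. Therefore $M_{g,U}$ is invertible on each sector, and
$$
M_{g,U}^{-1}=M_{\bar g,\bar U}^{\,*}. \tag{3.5}
$$
On each sector, both $M_{g,U}$ and its inverse are entire in $(g,U)$.

Return to real parameters. Let $k_t(a,f)=(e^{i\varepsilon t}a,\ e^{i\varepsilon x}f(x))$ and $K_t=\Lambda(k_t)$. Solving the boundary value problem along characteristics gives
$$
e^{-ith}=T_t\,k_t^{-1}m_g(t,0)\,k_0,\qquad t\ge0 .
$$
Since $V$ commutes with $\Lambda(T_t)$ and $K_t$, it follows that
$$
e^{-itH}=\Lambda(T_t)\,K_t^*\,M_{g,U}(t,0)\,K_0 .
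$$
Conjugation by $K_t$ preserves $\mathcal D$, and conjugation by $K_0$ commutes with $\mathsf E$. Thus it suffices to prove (3.3) for $\varepsilon=0$, in which case
$$
\tau_t(X)=M_{g,U}(t,0)^{-1}X\,M_{g,U}(t,0),\qquad X\in\mathcal D . \tag{3.6}
$$

We also record two causality properties, valid for every $\varepsilon$:
$$
\tau_t=\sigma_t\ \text{ on }\mathcal B[0,\infty)\quad(t\ge0),\qquad\tau_t(\mathcal A_\ell)\subset\mathcal A[0,t+\ell]\quad(t\ge\ell). \tag{3.7}
$$
For $U=0$ they follow from the formula for $e^{-ith}$. For general $U$, expand $\tau_t(X)$ in repeated commutators of $\tau_t^0(X)$ with $\tau_s^0(V)$, $0\le s\le t$. The latter are even elements of $\mathcal A[0,t]$, so they commute with $\mathcal B[t,\infty)$. Both properties follow.

For weak interaction, decay is elementary.

**Lemma 3.1.** *For $\Gamma>0$, $U\in\mathbb R$, $\varepsilon=0$ and $X\in\mathcal D$,*
$$
\|(1-\mathsf E)\tau_t(X)\|\le C\|X\|\,e^{-(\Gamma-3|U|/2)t},
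$$
*where $C$ is an absolute constant.*

*Proof.* By (3.4), $\tau_t^0(\gamma_j)=e^{-\Gamma t}\gamma_j+\beta_j(t)$ with $\beta_j(t)\in\mathcal B$. Since $V$ commutes with $\mathcal B$, Duhamel's formula reads
$$
\tau_t(\gamma_j)=e^{-\Gamma t}\gamma_j+\beta_j(t)+\frac{iU}2\int_0^te^{-\Gamma(t-s)}\tau_s(\Pi\gamma_j)\,ds .
$$
Up to sign, $\Pi\gamma_j$ is the product of the other three Majorana operators. Hence $\delta(t)=\max_{j,k}\|(1-\vartheta_k)\tau_t(\gamma_j)\|$ satisfies
$$
\delta(t)\le2e^{-\Gamma t}+\frac{3|U|}2\int_0^te^{-\Gamma(t-s)}\delta(s)\,ds .
$$
Gronwall's inequality gives $\delta(t)\le2e^{-(\Gamma-3|U|/2)t}$. Now expand $X$ in the products $\gamma_I$ and use $\|(1-\mathsf E)Y\|\le\frac12\sum_k\|(1-\vartheta_k)Y\|$. ∎

## §4. Exchange of two impurities with complex conjugate parameters

Couple two dots to the same lead, so that one-particle vectors have the form $(a_1,a_2,f)$. Give dot $k$ complex parameters $(g_k,U_k)$, with $\Gamma_k=g_k^2/2$. Let $m_k,F_k,M_k,\Pi_k,V_k$ be the operators of §3 for dot $k$, acting trivially on the other dot. Assume that
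$$
U_1\Gamma_1=U_2\Gamma_2,\qquad\Gamma_1+\Gamma_2\ne0 . \tag{4.1}
$$
In this section, $2\times2$ matrices act on the dot index. They are extended to the leads by the identity under $\Lambda$ and by zero under $d\Lambda$.

We first compute the product of the two propagators over a common interval $(s,t)$. The operator $V_1$ commutes with $F_2$ and $V_2$, and $V_2$ commutes with $F_1$. Moreover, $F_1$ and $F_2$ commute when their time intervals do not overlap, because $m_1$ and $m_2$ then act on orthogonal summands.

Multiply the Dyson series for $M_2$ and $M_1$. In each term, split the free propagators at all insertion times and collect the factors belonging to each subinterval. The result is
$$
M_2M_1=(F_2F_1)[-i(V_1+V_2)] .
$$

By (3.4), the product $m_2m_1$ is described by
$$
a_1'=-\Gamma_1a_1-g_1f,\qquad a_2'=-\Gamma_2a_2-g_2(f+g_1a_1),
$$
with output $f+g_1a_1+g_2a_2$ on $(s,t)$. Put $\mathbf a=(a_1,a_2)^T$ and $\mathbf g=(g_1,g_2)^T$. Then the output is $f+\mathbf g^T\mathbf a$, and
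$$
\mathbf a'=-\tfrac12\mathbf g\mathbf g^T\mathbf a-\mathbf gf+\tfrac12g_1g_2\,\mathsf j\,\mathbf a,\qquad\mathsf j=\begin{pmatrix}0&1\\-1&0\end{pmatrix}. \tag{4.2}
$$
For $m_1m_2$, only the sign of the last term changes.

Let $F_0$ be the second quantization of the propagator obtained by omitting that term, and let $J=d\Lambda(\mathsf j)$. Variation of constants gives $F_2F_1=F_0[\frac12g_1g_2J]$ and $F_1F_2=F_0[-\frac12g_1g_2J]$. Therefore
$$
M_2M_1=F_0[Z_+],\qquad M_1M_2=F_0[Z_-],\qquad Z_\pm=\pm\tfrac12g_1g_2J-i(V_1+V_2). \tag{4.3}
$$

We next construct an operator that intertwines these two products. Choose a complex angle $\varphi$ with
$$
\cos2\varphi=\frac{\Gamma_1-\Gamma_2}{\Gamma_1+\Gamma_2},\qquad\sin2\varphi=\frac{g_1g_2}{\Gamma_1+\Gamma_2},
$$
and consider the reflection
$$
\rho=\frac{2\mathbf g\mathbf g^T}{\mathbf g^T\mathbf g}-1=\begin{pmatrix}\cos2\varphi&\sin2\varphi\\ \sin2\varphi&-\cos2\varphi\end{pmatrix},\qquad Q=\Lambda(\rho).
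$$
We have $\rho^2=1$, $\rho\mathbf g=\mathbf g$, $\mathbf g^T\rho=\mathbf g^T$ and $\rho\mathsf j\rho=-\mathsf j$. Hence
$$
Q^2=1,\qquad QF_0=F_0Q,\qquad QJ=-JQ .
$$

Since $\Pi_1=\Lambda(\operatorname{diag}(-1,1))$ and $\Pi_2=\Lambda(\operatorname{diag}(1,-1))$, multiplication of $2\times2$ matrices gives
$$
Q\Pi_2=e^{-2\varphi J},\qquad Q\Pi_1=e^{(\pi-2\varphi)J},\qquad\Pi_kQ=(Q\Pi_k)^{-1}.
$$
There are two spin components, so the skew-adjoint operator $J$ has only the eigenvalues $in$ with $n=0,\pm1,\pm2$. On the eigenspace $J=in$,
$$
[Q,V_1+V_2]=-\frac i2\bigl(U_2+(-1)^nU_1\bigr)\sin2n\varphi .
$$
Condition (4.1) implies $(U_1+U_2)\cos2\varphi=U_2-U_1$. This makes the value at $n=2$ twice the value at $n=1$, so the right side is linear in $n$. Thus
$$
[Q,V_1+V_2]=\frac{U_1-U_2}{2(\Gamma_1+\Gamma_2)}\,g_1g_2J . \tag{4.4}
$$

For a scalar $\alpha$,
$$
(Q+\alpha)Z_+-Z_-(Q+\alpha)=\alpha g_1g_2J-i[Q,V_1+V_2].
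$$
By (4.4), we can choose $\alpha$ to make this vanish. Since $Q$ commutes with $F_0$, formula (4.3) then yields the exchange relation
$$
R\,M_2M_1=M_1M_2\,R,\qquad R=Q+\frac{i(U_1-U_2)}{2(\Gamma_1+\Gamma_2)} . \tag{4.5}
$$

Now take $(g_1,U_1)=(g,U)$ and $(g_2,U_2)=(\bar g,\bar U)$, where
$$
U\Gamma\in\mathbb R,\qquad\operatorname{Re}\Gamma>0,\qquad|\kappa|<1,\qquad\kappa=\frac{\operatorname{Im}U}{2\operatorname{Re}\Gamma}. \tag{4.6}
$$
Then (4.1) holds, $R=Q-\kappa$, and $R^{-1}=(Q+\kappa)/(1-\kappa^2)$.

Let $\mathsf s$ interchange the two dots, and let $S=\Lambda(\mathsf s)$. Put $A=M_1$ and $B=SAS$. Thus $B$ is the propagator of the second dot with parameters $(g,U)$, and $M_2=(B^*)^{-1}$ by (3.5). Inverting (4.5) and multiplying by $A$ on both sides, we get
$$
B^*(Q+\kappa)A=A(Q+\kappa)B^* .
$$
Multiplication by $S$ on the left gives
$$
A^*GA=BGB^*,\qquad G=SQ+\kappa S . \tag{4.7}
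$$

It remains to show that $G$ is positive. For $\operatorname{Re}z>0$ write
$$
\nu(z)=\frac{|z|+|\operatorname{Im}z|}{\operatorname{Re}z}.
$$
For the present parameters,
$$
\mathsf s\rho=\frac1{\operatorname{Re}\Gamma}\begin{pmatrix}|\Gamma|&-i\operatorname{Im}\Gamma\\ i\operatorname{Im}\Gamma&|\Gamma|\end{pmatrix}.
$$
This matrix is positive, with eigenvalues $\nu(\Gamma)^{\pm1}$. Each occurs for two spin components, so $O=SQ=\Lambda(\mathsf s\rho)$ satisfies $\nu(\Gamma)^{-2}\le O\le\nu(\Gamma)^2$.

Since $SOS=O^{-1}$, we have $O^{1/2}SO^{1/2}=S$. Hence $G=O^{1/2}(1+\kappa S)O^{1/2}$, and
$$
(1-|\kappa|)\,\nu(\Gamma)^{-2}\le G\le(1+|\kappa|)\,\nu(\Gamma)^2 .
$$

Every element of the algebra of the second dot commutes with $A$. We apply Lemma 2.1 to (4.7) on the finite-particle vectors, and then restrict to vectors for which the first dot is empty. This gives a bound that does not depend on the time or on the number of particles.

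**Theorem 4.1.** *Under conditions (4.6), for all $X\in\mathcal D$ and $t\ge0$,*
$$
\|M_{g,U}(t,0)^{-1}X\,M_{g,U}(t,0)\|\le\nu(\Gamma)^4\,\frac{1+|\kappa|}{1-|\kappa|}\,\|X\| .
$$

## §5. Analytic continuation and the Kondo scale

We now complete the proof of Theorem 3.1. Fix the physical values $U\in\mathbb R$ and $\Gamma>0$. We shall join them to the region of Lemma 3.1 by a holomorphic family satisfying (4.6).

If $U=0$, take $\Gamma(z)=p_\pm(z)=z$ and $U(z)=0$. Otherwise, with $b$ as in (3.2), put
$$
w_\pm(z)=z^2+b\,(1+2\log z-\log b\pm i\pi),\qquad\operatorname{Re}z>0 .
$$
These functions omit the half-line $(-\infty,0]$. To see this, write
$$
w_+=b(1+\xi-e^\xi),\qquad\xi=2\log z-\log b+i\pi=x+iy,\qquad0<y<2\pi .
$$
If $w_+$ is real, then $y=e^x\sin y$. This forces $y<\pi$ and $x>0$, and so
$$
w_+/b=1+x-y\cot y>0 .
$$
The claim for $w_-$ follows from $w_-(z)=\overline{w_+(\bar z)}$.

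The principal square roots $p_\pm=\sqrt{w_\pm}$ are therefore holomorphic and have positive real parts. Define
$$
\Gamma(z)=\frac{p_++p_-}2,\qquad U(z)=-i\,(\operatorname{sign}U)\,(p_+-p_-).
$$
This family has the following properties.

1. The product $U(z)\Gamma(z)=\pi b\operatorname{sign}U$ is real.
2. We have $\operatorname{Re}\Gamma(z)>0$ and
$$
|\kappa(z)|=\frac{|\operatorname{Re}p_+-\operatorname{Re}p_-|}{\operatorname{Re}p_++\operatorname{Re}p_-}<1 .
$$
3. For $z>0$ we have $p_-=\overline{p_+}$, so both parameters are real. As $z\to+\infty$, $\Gamma(z)/z\to1$ and $U(z)\to0$.
4. By (3.2), $w_\pm(\lambda)=(\Gamma\pm i|U|/2)^2$. Hence $\Gamma(\lambda)=\Gamma$ and $U(\lambda)=U$.

Let us estimate the constant in Theorem 4.1 along this family. In the hyperbolic metric $|dz|/\operatorname{Re}z$, the distance from $z$ to the positive axis is $\log\nu(z)$, and the nearest point is $|z|$. The map $\Gamma(\cdot)$ sends the half-plane into itself and the positive axis into itself. The Schwarz–Pick lemma gives $\nu(\Gamma(z))\le\nu(z)$.

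The positive harmonic functions $\operatorname{Re}p_\pm$ agree at $|z|$. By Harnack's inequality, each changes by a factor of at most $\nu(z)$ between $|z|$ and $z$. Therefore
$$
\frac{1+|\kappa(z)|}{1-|\kappa(z)|}=\frac{\max_\pm\operatorname{Re}p_\pm}{\min_\pm\operatorname{Re}p_\pm}\le\nu(z)^2 .
$$
The constant in Theorem 4.1 is thus at most $\nu(z)^6$.

Fix $t>0$, an element $X\in\mathcal D$ with $\|X\|\le1$, and unit vectors $\psi,\psi'\in\mathcal F_0$. Put
$$
M_z=M_{\sqrt{2\Gamma(z)},\,U(z)}(t,0),\qquad u(z)=\bigl\langle\psi,(1-\mathsf E)(M_z^{-1}XM_z)\psi'\bigr\rangle .
$$
Only finitely many sectors contribute, so $u$ is holomorphic for $\operatorname{Re}z>0$. By the preceding estimate,
$$
|u(z)|\le2\nu(z)^6\le2\Bigl(\frac{2|z|}{\operatorname{Re}z}\Bigr)^6 . \tag{5.1}
$$
By Lemma 3.1 and property 3, for each $0<t'<t$ the function $e^{t'z}u(z)$ is bounded as $z\to+\infty$ along the real axis.

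Fix $x_0>0$ and consider
$$
v(z)=z^{-6}e^{t'(z-x_0)}u(z),\qquad\operatorname{Re}z\ge x_0 .
$$
This function has exponential type. It is bounded on the real ray, and by (5.1) its modulus is at most $2(2/x_0)^6$ on the line $\operatorname{Re}z=x_0$. The Phragmén–Lindelöf principle in each of the two quadrants shows that $v$ is bounded. The same principle in the half-plane then gives $|v|\le2(2/x_0)^6$ throughout. Letting $t'\uparrow t$, we obtain
$$
|u(\lambda)|\le2\Bigl(\frac{2\lambda}{x_0}\Bigr)^6e^{-t(\lambda-x_0)},\qquad0<x_0\le\lambda .
$$

If $\lambda t\ge6$, the choice $x_0=6/t$ gives
$$
|u(\lambda)|\le2(e\lambda t/3)^6e^{-\lambda t}\le2D(t).
$$
If $\lambda t\le6$, then $D(t)\ge1$, while $|u(\lambda)|\le2$ by (5.1). Taking the supremum over $\psi,\psi'$ and using (3.6) proves Theorem 3.1. ∎

## §6. The Møller isomorphism and the steady states

Let $X\in\mathcal A_\ell$ and $t\ge\ell$. By (3.1) and (3.7),
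$$
\tau_\ell(X)=\sum_I\gamma_IB_I,\qquad B_I\in\mathcal B[0,2\ell],\quad\|B_I\|\le\|X\| .
$$
Hence $\tau_t(X)=\sum_I\tau_{t-\ell}(\gamma_I)\,\sigma_{t-\ell}(B_I)$. Applying Theorem 3.1 to the fifteen nonempty sets $I$, we get
$$
\|(1-\mathsf E)\tau_t(X)\|\le30D(t-\ell)\|X\| . \tag{6.1}
$$

Put $X_t=\sigma_{-t}\mathsf E\tau_t(X)$. This element lies in $\mathcal B[-t,\ell]$ and is even if $X$ is even. Since $\mathsf E\tau_t(X)\in\mathcal B[0,\infty)$, its further evolution is free by (3.7). Consequently,
$$
\|\sigma_{-t'}\tau_{t'}(X)-X_t\|\le30D(t-\ell)\|X\|\qquad\text{for all }t'\ge t .
$$
Thus the norm limit $\Omega(X)=\lim_{t\to\infty}\sigma_{-t}\tau_t(X)$ exists, and
$$
\Omega(X)\in\mathcal B(-\infty,\ell],\qquad\|\Omega(X)-X_t\|\le30D(t-\ell)\|X\| . \tag{6.2}
$$

By density, the limit exists on all of $\mathcal A$. It is an isometric $*$-homomorphism into $\mathcal B$ and satisfies $\Omega\tau_t=\sigma_t\Omega$. Its range is closed and $\sigma$-invariant, and it contains $\mathcal B[0,\infty)$ by (3.7). Hence the range is $\mathcal B$.

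Finally, let $X,Y\in\mathcal A_\ell$, one of them even, and let $t\ge2\ell$. The element $\sigma_t(X_{t-\ell})\in\mathcal B[\ell,\infty)$ commutes with $\Omega(Y)$. By (6.2), it is within $30D(t-2\ell)\|X\|$ of $\Omega(\tau_t(X))$. We collect these conclusions.

**Theorem 6.1.** *For all $U\in\mathbb R$, $\Gamma>0$ and $\varepsilon$, the Møller morphism $\Omega$ exists and is an isomorphism of $(\mathcal A,\tau)$ onto $(\mathcal B,\sigma)$. For $X\in\mathcal A_\ell$,*
$$
\|\sigma_{-t}\tau_t(X)-\Omega(X)\|\le60D(t-\ell)\|X\|,\qquad t\ge\ell .
$$
*If $X,Y\in\mathcal A_\ell$ and one of them is even, then*
$$
\|[\tau_t(X),Y]\|\le60D(t-2\ell)\|X\|\|Y\|,\qquad t\ge2\ell .
$$

**Corollary 6.1.** *Let $\omega$ be a state on $\mathcal A$ such that $\omega\circ\sigma_t$ converges pointwise on $\mathcal B$ to a state $\omega_{\rm in}$ as $t\to+\infty$. Then $\omega\circ\tau_t$ converges pointwise on $\mathcal A$ to the steady state $\omega_+=\omega_{\rm in}\circ\Omega$. If $\omega=\omega_{\rm in}$ on $\mathcal B[0,\infty)$, then*
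$$
|\omega(\tau_t(X))-\omega_+(X)|\le60D(t-\ell)\|X\|,\qquad X\in\mathcal A_\ell,\quad t\ge\ell .
$$

*Proof.* The first assertion follows from $\|\tau_t(X)-\sigma_t\Omega(X)\|\to0$. For the second, the $\sigma$-invariance of $\omega_{\rm in}$ gives $\omega(\mathsf E\tau_t(X))=\omega_{\rm in}(X_t)$. Now use (6.1) and (6.2). ∎

The corollary applies to leads in Fermi–Dirac states with arbitrary temperatures $T_l\ge0$ and chemical potentials $\mu_l$. The initial state of the dot and its correlations with the leads are arbitrary.

A quasi-free group has exactly one KMS state at each positive temperature. It has exactly one ground state if zero is not an eigenvalue of its one-particle generator [24, §5.3]. Since $\Omega$ commutes with gauge transformations, the Anderson model has exactly one equilibrium state for each temperature $T\ge0$ and each chemical potential.

We finish by showing that the isomorphism survives small local perturbations, which need not respect the exchange relation. Let $W\in\mathcal A_\ell$ be even and self-adjoint, let $\tau^W$ be generated by $H+W$, and put $L=2\ell+1/\lambda$. For $X\in\mathcal A_m$, the Dyson series gives
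$$
\Omega\bigl(\tau_{-t}\tau_t^W(X)\bigr)=\sum_{n\ge0}i^n\int_{0<s_1<\dots<s_n<t}\bigl[\sigma_{-s_n}\Omega(W),\dots,[\sigma_{-s_1}\Omega(W),\Omega(X)]\dots\bigr]\,ds . \tag{6.3}
$$

Take successive differences of the approximants $X_{m+k/\lambda}$, $k=1,2,\dots$. By (6.2), this gives a decomposition
$$
\Omega(X)=\sum_{k\ge1}X^{(k)},\qquad X^{(k)}\in\mathcal B[-m-k/\lambda,\,m],\qquad\sum_ke^{k/2}\|X^{(k)}\|\le C_0\|X\|,
$$
with an absolute constant $C_0$. Decompose $\Omega(W)$ in the same way into even terms $W^{(k)}$.

Insert $X^{(k_0)},W^{(k_1)},\dots,W^{(k_n)}$ into (6.3). The $j$th commutator vanishes if the support of $\sigma_{-s_j}(W^{(k_j)})$ lies to the left of all preceding supports. A nonzero term therefore satisfies
$$
s_j\le\max\Bigl\{m+Lk_0,\ \max_{1\le i<j}(s_i+Lk_i)\Bigr\}\qquad\text{for every }j .
$$
By induction, $s_n\le s_*:=m+L(k_0+\dots+k_n)$. The corresponding region of integration has volume at most
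$$
s_*^n/n!\le(2L)^ne^{s_*/2L}.
$$

Summing over $k_0,\dots,k_n$, we find that the $n$th integral in (6.3) converges absolutely for $t=\infty$. It is bounded by
$$
C_0\,e^{m/2L}\,(4C_0L\|W\|)^n\,\|X\| . \tag{6.4}
$$
If $4C_0L\|W\|<1$, then $\tau_{-t}\tau^W_t(X)$ converges in norm, since $\Omega$ is isometric. Hence so does
$$
\sigma_{-t}\tau^W_t(X)=\sigma_{-t}\tau_t\bigl(\tau_{-t}\tau_t^W(X)\bigr).
$$
Its limit $\Omega_W(X)\in\mathcal B$ is the series (6.3) with $t=\infty$. By density, $\Omega_W$ exists on all of $\mathcal A$.

By Duhamel's formula, $\tau^W_t=\sigma_t$ on $\mathcal B[\ell,\infty)$ for $t\ge0$. As before, this shows that $\Omega_W$ is onto.

The bound (6.4) does not use the self-adjointness of $W$, so the series is holomorphic in $W$. A change of $U$ or $\varepsilon$ is a perturbation with $\ell=0$. This establishes our last result.

**Theorem 6.2.** *There is an absolute constant $c_0>0$ with the following property. For all $U\in\mathbb R$, $\Gamma>0$ and $\varepsilon$, and for every even self-adjoint $W\in\mathcal A_\ell$ with*
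$$
\|W\|<\frac{c_0\lambda}{1+2\ell\lambda},
$$
*the Møller morphism of $H+W$ exists and is an isomorphism of $(\mathcal A,\tau^W)$ onto $(\mathcal B,\sigma)$.*

*For each local $X$, the element $\Omega(X)$ is norm real-analytic in $(U,\varepsilon)$ on the whole parameter space. Its radius of convergence at each point is at least an absolute constant times $\lambda$. The same holds for $\omega_+(X)$, for every fixed incoming state $\omega_{\rm in}$.*
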